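\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{m}}
\newcommand{\Inv}{\mathrm{U}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hol}{\mathcal{H}}
\newcommand{\Log}{\mathrm{L}}
\newcommand{\dcroc}[1]{[\![ #1 ]\!]}
\newcommand{\wideg}{\operatorname{wideg}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Frac}{\operatorname{Frac}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{coroA}{Corollary A}
\newtheorem*{theoB}{Theorem B}
\newtheorem*{theoC}{Theorem C}
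\theoremstyle{remark}
\newtheorem{exem}[theo]{Example}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[Commuting power series over nonarchimedean fields]{Commuting power series over arbitrary nonarchimedean fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lubin predicted that commuting $p$-adic power series come from formal groups. We study this prediction over an arbitrary complete nonarchimedean field. We show that a surjective self-map of the open unit disk, with an attracting fixed point of nonzero multiplier, is an endomorphism of a formal group exactly when its iterates have simple roots and the multipliers of its commutant generate a nondiscrete group. We also characterize the finite cyclic quotients of such endomorphisms, in finite Weierstrass degree. Finally, we show that the semi-conjugacy form of Lubin's conjecture is false over $\Cp$. The counterexample comes from the Carlitz module by untilting.
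\end{abstract}

\maketitle

\section*{Introduction}

Let $K$ be a field that is complete for a nontrivial nonarchimedean absolute value, with valuation ring $\OO_K$ and maximal ideal $\MM_K$. The characteristic and the value group of $K$ are arbitrary. For $K$ finite over $\Qp$, Lubin suggested that when an invertible and a noninvertible element of $X\cdot\OO_K\dcroc{X}$ commute under composition, ``there must be a formal group somehow in the background'' (page 341 of \cite{L94}). Cases of this have been proved by Li, Sarkis, Specter, Hsia, Berger, Poyeton and Debaisieux, among others (see \cite{Li96}, \cite{GS05}, \cite{HL}, \cite{JS}, \cite{B19}, \cite{Poy}, \cite{Deb}). In this article we examine the question over a general $K$. The answer is positive for series with simple roots, and negative in general.

As usual, $g\in X\cdot\OO_K\dcroc{X}$ is called \emph{invertible} or \emph{noninvertible} according as $|g'(0)|=1$ or $|g'(0)|<1$, and \emph{stable} if $g'(0)$ is nonzero and of infinite order. We call two series \emph{independent} if their derivatives at $0$ are multiplicatively independent elements of $K^\times$. For instance, a stable noninvertible series and a stable invertible series are independent. Roots are always taken in the open unit disk, and formal groups are one-dimensional formal group laws.

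Let $\|g\|$ be the supremum of the absolute values of the coefficients of $g$. We have $\|g\|=1$ exactly when $g$ maps the open unit disk onto itself. This holds if the Weierstrass degree $\wideg(g)$ is finite, that is if $g\not\equiv0\bmod\MM_K$, and it is a weaker condition when the valuation is not discrete. Given $f$, let $G_f$ be the subgroup of $K^\times$ generated by the nonzero numbers $g'(0)$, where $g\in X\cdot\OO_K\dcroc{X}$ commutes with $f$.

\begin{theoA}
Let $f\in X\cdot\OO_K\dcroc{X}$ be a noninvertible stable series with $\|f\|=1$. There is a formal group $S$ over $\OO_K$ with $f\in\End(S)$ if and only if
\begin{enumerate}
\item all iterates of $f$ have simple roots, and
\item the group $G_f$ is not discrete in $K^\times$.
\end{enumerate}
In that case, every element of $X\cdot\OO_K\dcroc{X}$ that commutes with $f$ lies in $\End(S)$.
\end{theoA}

The hypothesis $\|f\|=1$ cannot be removed (example \ref{small}). In most situations a single commuting series is enough to ensure (2).

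\begin{coroA}
Let $f\in X\cdot\OO_K\dcroc{X}$ be a noninvertible stable series with $\|f\|=1$, all of whose iterates have simple roots. Let $g\in X\cdot\OO_K\dcroc{X}$ commute with $f$ and be independent of $f$. Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $f\not\equiv0\bmod\MM_K$;
\item[(b)] $g$ is invertible;
\item[(c)] $K$ is a subfield of $\Cp$, or of the completed algebraic closure of $\Fp(\!(t)\!)$.
\end{enumerate}
Then $f$ and $g$ are endomorphisms of a formal group over $\OO_K$.
\end{coroA}

Multiple roots appear when a formal group is divided by a finite group of automorphisms (page 344 of \cite{L94}). Following \cite{Li97}, we say that $f$ is \emph{semi-conjugate} to $f_S$ if $f\circ h=h\circ f_S$ for an integral series $h$ without constant term. We require that $\|h\|=1$. This is automatic if $h\neq0$ and $\|f_S\|=1$ (lemma \ref{power}), and without it every noninvertible stable series would be semi-conjugate to a homothety. Let $\Lambda$ be the set of roots of the iterates of $f$. The multiplicity of $z\in\Lambda$ as a root of $f^{\circ n}$ is the same for all large $n$, and we denote it by $e(z)$.

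\begin{theoB}
Let $f\in X\cdot\OO_K\dcroc{X}$ be a noninvertible stable series with $f\not\equiv0\bmod\MM_K$, which commutes with an element of $X\cdot\OO_K\dcroc{X}$ independent of $f$. For $m\geq1$, the following are equivalent.
\begin{enumerate}
\item We have $e(z)=m$ for all but finitely many $z\in\Lambda$.
\item There are a complete extension $K'$ of $K$, a formal group $S$ over $\OO_{K'}$, an endomorphism $f_S$ of $S$, a cyclic group $\Gamma$ of $m$ automorphisms of $S$ commuting with $f_S$, and a $\Gamma$-invariant series $h\in X^m\cdot\OO_{K'}\dcroc{X}^\times$, such that $f\circ h=h\circ f_S$.
\end{enumerate}
If they hold, $S$ and $h$ can be chosen so that every element of $X\cdot\OO_K\dcroc{X}$ commuting with $f$ is semi-conjugate by $h$ to an endomorphism of $S$.
\end{theoB}

For $K$ finite over $\Qp$, the semi-conjugacy form of Lubin's conjecture (see the introductions of \cite{B19} and \cite{Poy}) asserts that no condition on the multiplicities is needed for $f$ to be semi-conjugate to an endomorphism. Over $\Cp$ this is false, for every prime $p$.

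\begin{theoC}
Let $K$ be the completion of $\Qp(\mu_{p^\infty})$. There are commuting stable series $f,u\in X\cdot\OO_K\dcroc{X}$, with $u$ invertible and $\wideg(f)=p$, such that $f$ is not semi-conjugate to an endomorphism of a formal group over the integers of any complete extension of $K$.

More precisely, for $k\geq1$, the roots of $f^{\circ k}$ that are not roots of $f^{\circ k-1}$ have multiplicity $p^{\lceil\log_pk\rceil}$.
\end{theoC}

A formal group is still in the background of this example, but it lives in characteristic $p$. It is the Carlitz module over the tilt of $K$, and the set $\Lambda$ is a quotient of its torsion.

The closest earlier results all concern finite extensions of $\Qp$, with $f\not\equiv0\bmod\MM_K$ and $g$ invertible. Berger \cite[Theorem A]{B19} obtained the conclusion of Corollary A when $e(K/\Qp)\leq p-1$ and the derivatives of the invertible series commuting with $f$ contain an open subgroup of $\OO_F^\times$, for a subfield $F$ containing $f'(0)$. He also reports Specter's remark that the bound on $e(K/\Qp)$ is not needed if $f'(0)$ is a uniformizer. Debaisieux \cite{Deb} treated all finite $K/\Qp$, when $\wideg(f)=p$, $f'(0)$ is a uniformizer of $\Zp$ and $g'(0)\in\Zp^\times$. Corollary A contains these results, and it also covers equal characteristic, nondiscrete valuations, infinite Weierstrass degree and pairs of noninvertible series. Theorem B of \cite{B19} assumes that all nonzero points of $\Lambda$ have multiplicity $m$, which forces $p\nmid m$. Our Theorem B allows wild quotients, such as the example that ends \cite{B19}.

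Two questions are not settled here. We do not prove that the multiplicities are almost all equal when the valuation of $K$ is discrete. We also do not decide whether Corollary A remains true when (a), (b) and (c) all fail.

Section \ref{dyn} contains preliminaries. We prove Theorem A and its corollary in \S\ref{fg}, Theorem B in \S\ref{quot}, and Theorem C in \S\ref{tilt}.

\section{Commuting power series}\label{dyn}

Fix an extension $C$ of $K$ that is algebraically closed and spherically complete, with $|C^\times|=\mathbf{R}_{>0}$, and let $v=-\log|\cdot|$. Let $D=\MM_C$, let $D[r]$ be the closed disk of radius $r$ around $0$, and let $\Hol(r)$ be the ring of analytic functions on $D[r]$. For a Laurent series $\phi=\sum\phi_iX^i$, put $\|\phi\|_r=\sup|\phi_i|r^i$ and $\|\phi\|=\sup|\phi_i|$. If $\phi$ is bounded on an annulus $r_0\leq|x|<1$, then $\|\phi\|_r\to\|\phi\|$ as $r\to1$. We write Taylor expansions as
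\[ \delta_y\phi(Y)=\phi(y+Y)-\phi(y)=\sum_{i\geq1}(\partial_i\phi)(y)\,Y^i. \]

We use the following consequences of the theory of Newton polygons. A nonzero $g\in X\cdot\Hol(r)$ defines a finite map from $D[r]$ onto $D[\|g\|_r]$, whose degree is the number of roots of $g$ in $D[r]$. An analytic function on $D$ with finitely many roots is the product of a polynomial and a unit of $\OO_C\dcroc{X}$. If $\phi$ is bounded on $D$ and $\phi(0)\neq0$, we have Jensen's formula
\begin{equation}\label{jensen}
\sum_{x\in D}\ord_x(\phi)\,v(x)=v(\phi(0))+\log\|\phi\|.
\end{equation}
Finally, if $\phi\in Y\cdot\OO_C\dcroc{Y}$ and $b=\phi'(0)\neq0$, then $b^{-2}\phi(bY)$ is invertible over $\OO_C$, so that
\begin{equation}\label{inverse}
\text{the coefficient of $Y^j$ in $\phi^{\circ-1}$ has absolute value at most $|b|^{1-2j}$.}
\end{equation}

\begin{lemm}\label{factor}
Let $g\in X\cdot\OO_K\dcroc{X}$ have finite Weierstrass degree $d$, and let $\phi\in\OO_K\dcroc{X}$. Suppose that for all small $y\neq0$, the fiber $g^{-1}(y)$ has $d$ distinct points and $\phi$ is constant on it. Then $\phi=a\circ g$ for some $a\in\OO_K\dcroc{X}$.
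\end{lemm}

\begin{proof}
By Weierstrass division, $\phi=\sum_{i<d}X^ia_i(g(X))$ with $a_i\in\OO_K\dcroc{X}$. For small $y\neq0$, the polynomial $\sum_{i<d}a_i(y)X^i$ takes the same value at $d$ points. Hence $a_i=0$ for $i\geq1$.
\end{proof}

From now on, $f\in X\cdot\OO_K\dcroc{X}$ is noninvertible and stable, and $\lambda=f'(0)$. The following construction is due to Lubin (\S\S1--2 of \cite{L94}). We recall the proof, since our field is more general.

\begin{prop}\label{log}
The sequence $f^{\circ n}/\lambda^n$ converges in every $\Hol(r)$, $r<1$, to a series $\Log\in X+X^2\cdot K\dcroc{X}$ with $\Log\circ f=\lambda\Log$. The roots of $\Log$ are the points $z\in\Lambda$, with multiplicities $e(z)$. The elements of $X\cdot K\dcroc{X}$ that commute with $f$ are the series $[\nu]=\Log^{\circ-1}(\nu\Log)$ with $\nu\in K$. If $\nu\neq0$ and $[\nu]\in\OO_K\dcroc{X}$, then $\|[\nu]\|=1$ if and only if $\Log$ is unbounded.
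\end{prop}

\begin{proof}
We have $f^{\circ n}/\lambda^n=X\prod_{i<n}f_1(f^{\circ i}(X))$, where $f_1=f/(\lambda X)$ is bounded and $f_1(0)=1$. Since $\|f^{\circ i}\|_r\leq r\max(|\lambda|,r)^i$, the product converges, and the first two assertions follow. The third holds because only linear series commute with $\lambda X$. If $\|[\nu]\|<1$, then $\Log=\nu^{-1}\Log\circ[\nu]$ is bounded. Conversely, suppose that $\Log$ is bounded and $\|[\nu]\|=1$. Then $\|\Log\|=|\nu|\cdot\|\Log\|$, so that $|\nu|=1$. This proves the last assertion for $|\nu|<1$, and its ``if'' part for all $\nu$. The ``only if'' part is asserted, and will be used, only for $|\nu|<1$.
\end{proof}

Until the end of \S\ref{quot}, except in example \ref{small}, we assume that $\|f\|=1$. Let $M_f$ be the monoid of those $\nu\in K^\times$ for which $[\nu]\in\OO_K\dcroc{X}$, and let $\Inv_f'(0)=M_f\cap\OO_K^\times$ be its group of units. The elements of $G_f$ are the quotients of two elements of $M_f$. By proposition \ref{log}, $\Log$ is unbounded and $[\nu]$ maps $D$ onto $D$ for all $\nu\in M_f$.

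The next result extends corollary 3.2.1 of \cite{L94}. Since $f'$ may have infinitely many roots, we count them with weights.

\begin{prop}\label{crit}
If $G_f/\lambda^\ZZ$ is infinite, then all roots of $\Log'$ lie in $\Lambda$. If in addition all iterates of $f$ have simple roots, then $\Log'$ and the series $[\nu]'/\nu$, for $\nu\in M_f$, belong to $1+X\cdot\OO_K\dcroc{X}$.
\end{prop}

\begin{proof}
For $\phi\neq0$ analytic on $D$ and $t\in C^\times$, let
\[ n(\phi,t)=\sum_{\Log(x)=t}\ord_x(\phi)\,v(x)\in[0,+\infty]. \]
Let $\nu\in M_f$. By \eqref{jensen}, the valuations of the roots of $[\nu]-y$ add up to $v(y)$, for every nonzero $y\in D$. Hence $n(\phi\circ[\nu],t)=n(\phi,\nu t)$. The formulas $\nu\Log'=(\Log'\circ[\nu])\cdot[\nu]'$ and $\Log'=\prod_{i\geq0}(f'\circ f^{\circ i})/\lambda$ now give
\[ n(\Log',t)\geq n(\Log',\nu t)\quad\text{and}\quad n(\Log',t)=\sum_{i\geq0}n(f',\lambda^it). \]
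The function $W(t)=\sum_{i\in\ZZ}n(f',\lambda^it)=\lim_{i\to+\infty}n(\Log',\lambda^{-i}t)$ therefore satisfies $W(t)\geq W(\nu t)$. The two sides have the same sum over $C^\times/\lambda^\ZZ$, and this sum is at most $v(\lambda)$ by \eqref{jensen} applied to $f'$. So $W(t)=W(\nu t)$ for all $t$. Thus $W$ is summable and invariant under the infinite group $G_f/\lambda^\ZZ$, which implies that $W=0$. This is the first assertion. If the roots of $\Log$ are simple, it follows that $\Log'$ has no root, and then $[\nu]'$ has no root either.
\end{proof}

We now show that in finite Weierstrass degree, an independent series can be replaced by an invertible one. The division step in the proof is of the same kind as Li's isogeny theorem \cite{LiTAMS}.

\begin{prop}\label{finite}
If $q=\wideg(f)$ is finite, then $\wideg([\nu])$ is finite for all $\nu\in M_f$, and $\lambda^\ZZ\cdot\Inv_f'(0)$ has finite index in $G_f$. In particular, if $f$ commutes with an independent integral series, then it commutes with a stable invertible series.
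\end{prop}

\begin{proof}
For $R>0$, let $D_R=D[r]$ where $\|\Log\|_r=R$, and let $N(R)$ be the degree of $\Log$ on $D_R$. If $\nu\in M_f$, then $[\nu]$ maps $D_{R/|\nu|}$ onto $D_R$ with degree $N(R/|\nu|)/N(R)$. This is the number of roots of $[\nu]$ in $D_{R/|\nu|}$, so it is a nondecreasing function of $R$.

Choose $R_0$ with $N(R_0)=1$, and $R_1$ such that $N(R/|\lambda|)=qN(R)$ for $R\geq R_1$. On $[R_1,+\infty)$, the function $N(R/|\nu|)/N(R)$ is invariant under $R\mapsto R/|\lambda|$, hence constant. The set $\Lambda(\nu)$ of roots of $[\nu]$ therefore satisfies
\begin{equation}\label{sandwich}
\Lambda\cap D_{R_0/|\nu|}\subset\Lambda(\nu)\subset\Lambda\cap D_{R_1/|\nu|}.
\end{equation}
It is finite and $\|[\nu]\|=1$, so $\wideg([\nu])$ is finite.

We claim that if $\nu,\nu'\in M_f$ and $\Lambda(\nu)\subset\Lambda(\nu')$, then $\nu'/\nu\in M_f$. For small $y\neq0$, the roots $x$ of $[\nu]-y$ are simple and close to $\Lambda(\nu)$. Hence $[\nu'](x)$ lies in $D_{R_0}$, where $\Log$ is injective, and $\Log([\nu'](x))=\nu'\Log(y)/\nu$ depends only on $y$. The claim follows from lemma \ref{factor}.

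Let $\varepsilon=|\lambda|R_0/R_1$. If $\nu\in M_f$ and $|\nu|\leq\varepsilon$, then $\nu/\lambda\in M_f$ by \eqref{sandwich} and the claim. So every element of $M_f$ is of the form $\lambda^n\nu$, with $\nu\in M_f$ and $|\nu|>\varepsilon$. For such $\nu$, there are finitely many possible sets $\Lambda(\nu)$ by \eqref{sandwich}, and $\Lambda(\nu)$ determines $\nu$ up to $\Inv_f'(0)$ by the claim. Hence $M_f$ has finite image in $G_f/(\lambda^\ZZ\cdot\Inv_f'(0))$, and this group is finite.
\end{proof}

\begin{lemm}\label{nondisc}
If $\|f'\|<1$ and $f$ commutes with a stable invertible series $u$, then $\Inv_f'(0)$ is not discrete.
\end{lemm}

\begin{proof}
Since $\|f'\|<\|f\|$, the residue characteristic $p$ is positive. By \eqref{jensen}, $f$ has a root $z\neq0$. As $u$ permutes the roots of $f$ in $D[|z|]$, we have $u^{\circ k}(z)=z$ for some $k\geq1$. The series $u^{\circ k}(X)/X-1$ is then not a unit, so that $\alpha=u'(0)^k\in1+\MM_K$. The elements $\alpha^{p^n}$ are distinct and tend to $1$.
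\end{proof}

The last lemma of this section will be used to show that a bounded function which is almost invariant under the commutant of $f$ is almost constant.

\begin{lemm}\label{separate}
Assume that $\|f'\|<1$. Let $\sigma=\sum_{n\in\ZZ}\sigma_nX^n$ be a bounded analytic function on an annulus $r_0\leq|x|<1$, and let $0<\kappa<\|\sigma-\sigma_0\|$. There exist $\rho>0$ and $r_1\in[r_0,1)$ with the following property. Let $g_1=[\nu_1]$ and $g_2=[\nu_2]$, with $\nu_1\neq\nu_2$ in $M_f$, and suppose that $\|g_2-g_1\|_s<\rho$ whenever $\|g_1\|_s\leq r_1$. Then there is $x\in D$ such that
\[ |g_1(x)|=|g_2(x)|>r_1\quad\text{and}\quad|\sigma(g_2(x))-\sigma(g_1(x))|>\kappa. \]
\end{lemm}

\begin{proof}
If $n\neq0$, then $(1+Y)^n\neq1$ over the residue field, so $\binom ni$ is a unit for some $i\geq1$. Hence $\sup_{i\geq1}\|\partial_i\sigma\|=\|\sigma-\sigma_0\|$. Choose $\rho<1$ such that $\max_{i\geq1}\|\partial_i\sigma\|\rho^i$ exceeds $\kappa$ and is attained at a single index $i_0$. We have $\|\partial_i\sigma\|_r\leq\|\sigma\|_r\,r^{-i}$, so only finitely many indices matter as $r\to1$. We can therefore choose $r_1>\max(\rho,r_0)$ such that for all $r\in[r_1,1)$, the number $\max_{i\geq1}\|\partial_i\sigma\|_r\,\rho^i$ exceeds $\kappa$ and is attained only at $i_0$.

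Let $d=\|g_2-g_1\|>0$. Since $f$ is surjective and commutes with $g_1$ and $g_2$, we have
\[ d=\|(g_2-g_1)\circ f\|=\|f\circ g_2-f\circ g_1\|\leq d\cdot\max(\|f'\|,d), \]
so that $d=1$. There is thus $s<1$ with $\|g_2-g_1\|_s=\rho$, and $r=\|g_1\|_s$ is larger than $r_1$ by hypothesis. For $x$ on the circle $|x|=s$ and outside finitely many of its residue classes, we have
\[ |g_1(x)|=r,\qquad|g_2(x)-g_1(x)|=\rho,\qquad|(\partial_{i_0}\sigma)(g_1(x))|=\|\partial_{i_0}\sigma\|_r. \]
In the Taylor expansion of $\sigma(g_2(x))-\sigma(g_1(x))$ at $g_1(x)$, the term of index $i_0$ then strictly dominates the others, and its absolute value exceeds $\kappa$.
\end{proof}

\section{Integrality of the group law}\label{fg}

We first check that the conditions of Theorem A are necessary. If $f\in\End(S)$, then pulling back the invariant differential of $S$ shows that $f'/\lambda$ is a unit, which gives (1). The series $S(X,f^{\circ n}(X))$ commute with $f$ and have derivative $1+\lambda^n$, which gives (2).

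Assume now (1) and (2). Then $G_f/\lambda^\ZZ$ is infinite, so proposition \ref{crit} applies. As in \cite{Li96} and \cite{B19}, we consider the formal group
\[ S(X,Y)=\Log^{\circ-1}(\Log(X)+\Log(Y))=\sum_{j\geq0}s_j(X)Y^j \]
over $K$. Every $[\nu]$ is an endomorphism of $S$, and we have to prove that $\|s_j\|\leq1$ for all $j$.

\begin{lemm}\label{flow}
The series $s_j$ are bounded, and $s_1=1/\Log'$. For $y\in D$, the series $S(y,Y)$ is the unique element of $y+Y\cdot C\dcroc{Y}$ such that $\Log(S(y,Y))=\Log(y)+\Log(Y)$. For every $r<1$, the series $[\alpha]$ belongs to $\Hol(r)$ if $\alpha$ is close to $1$, and $\|[\alpha]-X\|_r\to0$ as $\alpha\to1$.
\end{lemm}

\begin{proof}
If $x\in D$ and $|y|\leq|\lambda|$, then $|f(x+y)-f(x)|\leq|\lambda y|$. Iterating, we get $|\Log(x+y)-\Log(x)|\leq|y|$. Hence $\lambda^{-1}(\Log(X+\lambda Y)-\Log(X))$ belongs to $\OO_K\dcroc{X,Y}$, and its coefficient of $Y$ is the unit $\Log'$. Inverting it with respect to $Y$, we find series $b_i(X)$ such that $\|b_i\|\leq|\lambda|^{1-i}$ and $\Log(X+\sum_{i\geq1}b_i(X)T^i)=\Log(X)+T$. The lemma follows from the formulas
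\[ S(X,Y)=X+\sum_{i\geq1}b_i(X)\Log(Y)^i,\qquad[\alpha](X)=X+\sum_{i\geq1}b_i(X)\bigl((\alpha-1)\Log(X)\bigr)^i.\qedhere \]
\end{proof}

An element $\alpha=\nu_2/\nu_1$ of $G_f$ need not define a self-map of $D$, but only a correspondence $[\nu_2]\circ[\nu_1]^{-1}$. We show that all the branches of this correspondence are almost integral when $\alpha$ is close to $1$. As in Ritt's work on commuting rational functions \cite{Ritt}, the tool is a form of L\"uroth's theorem.

\begin{lemm}\label{luroth}
Let $A=\Hol(s)$, and let $A_1$ be a closed $C$-subalgebra of $A$ which is a Dedekind domain and over which $A$ is finite. There is $\xi\in X\cdot A$ such that $A_1=\{k\circ\xi,\ k\in\Hol(\|\xi\|_s)\}$.
\end{lemm}

\begin{proof}
The $A_1$-module $A$ is projective, of rank $d$ say. Let $\xi=\mathrm{N}_{A/A_1}(X)$, which is divisible by $X$ in $A$. We have $\dim_CA_1/\xi A_1=\dim_CA/XA=1$, so that $\xi$ has $d$ roots in $D[s]$. Hence $A$ is free of rank $d$ over the ring $A_2=\{k\circ\xi\}$. As $A_1$ is closed, it contains $A_2$. The two rings then have the same fraction field, and they are equal because $A_2$ is integrally closed.
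\end{proof}

\begin{prop}\label{branches}
Let $r<1$, and let $\nu_1,\nu_2\in M_f$ be such that $\alpha=\nu_2/\nu_1$ satisfies $|\alpha|=1$ and $[\alpha]\in\Hol(r)$. Put $g_i=[\nu_i]$. For every $x\in D$, the coefficient of $Y^j$ in $\phi_x=\delta_xg_2\circ(\delta_xg_1)^{\circ-1}$ has absolute value at most $r^{-3j}$.
\end{prop}

\begin{proof}
Choose $s\in(|x|,1)$ such that $s'=\|g_1\|_s$ is at least $r$. Since $\|\Log\circ g_1\|_s=\|\Log\circ g_2\|_s$, we also have $\|g_2\|_s=s'$. The ring $A=\Hol(s)$ is finite over $A_0=\{k\circ g_1,\ k\in\Hol(s')\}$. Let $A_1$ be the intersection of $A$ with the field $\Frac(A_0)(g_2)$. It is integrally closed, and it is finite over $A_0$, hence closed in $A$. Let $\xi$ be given by lemma \ref{luroth}, and rescale it so that $\|\xi\|_s=s'$. We get $g_i=k_i\circ\xi$, where $k_1$ and $k_2$ are self-maps of $D[s']$ that fix $0$.

As $g_1'$ has no root, neither does $k_1'$. So $|k_1'|$ is constant on $D[s']$, and the field extension defined by $k_1$ is separable. This extension is generated by $k_2$, so $k_2$ is injective on all but finitely many fibers of $k_1$. On the disk $B$ around $0$ that $k_1$ maps onto $D[r]$, we have $k_2=[\alpha]\circ k_1$. It follows that $k_1$ has degree $1$ on $B$. Since the radius of $B$ is less than $1$, we get $|k_1'(0)|\geq r$, and hence $|k_1'|\geq r$ on $D[s']$.

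Now $\phi_x=\delta_{\xi(x)}k_2\circ(\delta_{\xi(x)}k_1)^{\circ-1}$. If $|b|=s'$, the two series $b^{-1}\delta_{\xi(x)}k_i(bY)$ are integral. By \eqref{inverse}, the $j$-th coefficient of $b^{-1}\phi_x(bY)$ has absolute value at most $r^{1-2j}$. The proposition follows, since $s'\geq r$.
\end{proof}

\begin{theo}\label{integral}
We have $s_j\in\OO_K\dcroc{X}$ for all $j\geq0$.
\end{theo}

\begin{proof}
Suppose otherwise, and let $j\geq2$ be the smallest index with $\|s_j\|>1$. The series $\sigma=s_j/s_1$ is bounded, and $\sigma(0)=0$ because $S(0,Y)=Y$. Choose $r<1$ such that $\kappa=r^{-3j}$ is less than $\|\sigma\|=\|s_j\|$, and let $\rho$ and $r_1$ be given by lemma \ref{separate}. By condition (2) and lemma \ref{flow}, there is $\alpha=\nu_2/\nu_1\neq1$ in $G_f$ such that
\[ |\alpha-1|\cdot\|\sigma\|\leq1,\qquad[\alpha]\in\Hol(\max(r,r_1)),\qquad\|[\alpha]-X\|_{r_1}<\rho. \]

Let $g_i=[\nu_i]$, take $x\in D$, and put $y_i=g_i(x)$. Since $\Log\circ g_2=\alpha\Log\circ g_1$, we have $\Log(y_2+\phi_x(Y))=\alpha\Log(y_1+Y)$. By lemma \ref{flow}, this implies that
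\[ y_2+\phi_x\bigl(S(y_1,Y)-y_1\bigr)=S\bigl(y_2,[\alpha](Y)\bigr). \]
The coefficients of $Y$ give $\phi_x'(0)s_1(y_1)=\alpha s_1(y_2)$, and this number is a unit. We now compare the coefficients of $Y^j$. The series $s_1,\dots,s_{j-1}$ are integral, and proposition \ref{branches} applies both to $\phi_x$ and to $\phi_0=[\alpha]$. Hence
\[ |\phi_x'(0)s_j(y_1)-\alpha^js_j(y_2)|\leq\kappa. \]
Dividing by the above unit, we get $|\sigma(y_1)-\alpha^{j-1}\sigma(y_2)|\leq\kappa$. Therefore $|\sigma(g_1(x))-\sigma(g_2(x))|\leq\kappa$ for all $x\in D$.

On the other hand, if $\|g_1\|_s\leq r_1$, then $\|g_2-g_1\|_s=\|([\alpha]-X)\circ g_1\|_s<\rho$. So lemma \ref{separate} applies to $g_1$ and $g_2$, and gives a contradiction.
\end{proof}

This completes the proof of Theorem A. For Corollary A, we must show that $G_f$ is not discrete. In case (b), proposition \ref{crit} gives $\|f'\|=|\lambda|<1$, and we apply lemma \ref{nondisc}. Case (a) reduces to case (b) by proposition \ref{finite}. In case (c), the value group has rational rank one and the residue field is algebraic over $\Fp$. Some $\alpha=g'(0)^a\lambda^b$ with $a\neq0$ then lies in $1+\MM_K$, and the elements $\alpha^{p^n}$ are distinct and tend to $1$.

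\begin{exem}\label{small}
Let $K=\Qp$, let $n=p(p+1)$, and let $\Log=X+X^n/p$. Then $\Log'$ is a unit, and the series $b_i$ of lemma \ref{flow} satisfy $\|b_i\|\leq|p|^{1-i}$. Hence $f=\Log^{\circ-1}(p^2\Log)$ and $u=\Log^{\circ-1}((1+p^2)\Log)$ are integral, and $f$ satisfies (1) and (2) of Theorem A. The only formal group over $K$ having $f$ as an endomorphism is
\[ \Log^{\circ-1}(\Log(X)+\Log(Y))=X+Y-p^{-1}\bigl((X+Y)^n-X^n-Y^n\bigr)+\cdots, \]
which is not integral since $p\nmid\binom np$. Here $\|f\|<1$. See \cite{Li02} for earlier counterexamples to an unrestricted form of Lubin's conjecture.
\end{exem}

\section{Cyclic quotients}\label{quot}

We begin with the constraint that a semi-conjugacy puts on the multiplicities.

\begin{lemm}\label{power}
Let $f_S$ be an endomorphism of a formal group over $\OO_{K'}$, where $K'$ is a complete extension of $K$. Let $h\in X\cdot\OO_{K'}\dcroc{X}$ be a nonzero series with $f\circ h=h\circ f_S$, and let $m=\ord_0(h)$. Then $f_S$ is noninvertible and stable, its logarithm $\Theta$ has simple roots, and $\Log\circ h=a\Theta^m$ for some $a\neq0$. We have $\|h\|=1$ if and only if $\|f_S\|=1$, and in this case $e(z)$ divides $m$ for all $z\in\Lambda$.
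\end{lemm}

\begin{proof}
Comparing leading terms gives $f_S'(0)^m=\lambda$. The roots of $\Theta$ are simple since $f_S'/f_S'(0)$ is a unit. The series $\psi=\Log\circ h\circ\Theta^{\circ-1}$ satisfies $\psi(f_S'(0)X)=\lambda\psi(X)$, so $\psi=aX^m$. As $\Log$ is unbounded, $\Log\circ h$ is unbounded if and only if $\|h\|=1$. By proposition \ref{log}, $\Theta$ is unbounded if and only if $\|f_S\|=1$. In this case every $z\in\Lambda$ is of the form $h(x)$, and $e(z)\cdot\ord_x(h-z)=m$.
\end{proof}

This shows that (2) implies (1) in Theorem B. Indeed, $h$ is $\Gamma$-invariant and has degree $m$, so it is unramified at each point with trivial stabilizer. The other points are the roots of the nonzero endomorphisms $\gamma-\mathrm{id}$, with $\gamma\in\Gamma$. These commute with $f_S$, and $\wideg(f_S)=\wideg(f)$, so they have finitely many roots by proposition \ref{finite}.

In the rest of this section, $f$ is as in Theorem B and satisfies (1). We will prove (2) with $K'=C$. Let $q=\wideg(f)$, and fix $c\in C$ with $c^m=\lambda$.

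\begin{lemm}\label{orbifold}
Each $e(z)$ divides $m$, and $m\neq0$ in $K$. For a suitable $a\in C^\times$, the function $V=m^ma\,\Log^{m-1}/(\Log')^m$ belongs to $\OO_C\dcroc{X}$ and has finite Weierstrass degree. We have $|f'(x)|\to|c|$ as $|x|\to1$, and $\Inv_f'(0)$ is not discrete.
\end{lemm}

\begin{proof}
Every $z\in\Lambda$ has infinitely many iterated preimages under $f$, and their multiplicities are multiples of $e(z)$. So $e(z)$ divides $m$.

By proposition \ref{finite}, $f$ commutes with a stable invertible series. Given $z\in\Lambda$, some iterate $u$ of this series fixes $z$. From $\Log\circ u=u'(0)\Log$ we get $u'(z)^{e(z)}=u'(0)$, so $u'(z)$ is not a root of unity. The function $\theta=\Log/\Log'$ satisfies $\theta\circ u=u'\cdot\theta$, and the leading terms at $z$ show that $\ord_z(\theta)=1$. Hence $\ord_z(\Log')=e(z)-1$ and $e(z)\neq0$ in $K$. In particular $m\neq0$ in $K$.

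By proposition \ref{crit}, $\Log'$ has no root outside $\Lambda$, so the divisor of $V$ is $\sum_z(m-e(z))[z]$. It is effective and finite, and we choose $a$ so that $\|V\|=1$. Finally we have $(f')^m=\lambda\cdot(V\circ f)/V$, which gives the limit of $|f'(x)|$. Thus $\|f'\|=|c|<1$, and lemma \ref{nondisc} applies.
\end{proof}

Let $Z$ be the normalization of the rigid analytic curve $\{(X,\ell)\in D\times\mathbf{A}^1,\ a\ell^m=\Log(X)\}$. The group $\mu_m$ acts on $Z$, with quotient map $X:Z\to D$, and there is a single point $o$ above $0$. For $r<1$, let $Z_r$ be the part of $Z$ that lies above the annulus $r<|X|<1$.

\begin{lemm}\label{connected}
The curve $Z_r$ is connected for every $r\in(0,1)$.
\end{lemm}

\begin{proof}
The group $\mu_m$ permutes the components of $Z_r$ transitively. Suppose that there are $l\geq2$ of them. On one component, $\ell^{m/l}$ descends to the annulus, so $\Log=\psi^l$ for a Laurent series $\psi$ that converges for $r<|X|<1$. Near the boundary we then have $\psi\circ f=c_1\psi$, where $c_1^l=\lambda$.

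We use this equation to continue $\psi$ inwards (a similar continuation is used in \cite{Wei}). Let $r'=\|f\|_r$. The inverse image under $f$ of the annulus $r'<|X|<1$ is contained in the annulus $r<|X|<1$. The sheaf $f_*\OO_D$ is free with basis $1,X,\dots,X^{q-1}$. On this inverse image we can therefore write $\psi=\sum_{i<q}X^i\cdot\psi_i\circ f$, where the $\psi_i$ converge for $r'<|X|<1$. The uniqueness of such an expression near the boundary gives $\psi=c_1\psi_0$, so $\psi$ converges for $r'<|X|<1$. Repeating the argument, we find that $\psi$ converges on $D\setminus\{0\}$. This is impossible, since $\psi^l=\Log$ has a simple root at $0$.
\end{proof}

The map $\ell:Z\to\mathbf{A}^1$ is \'etale. Away from $\Lambda$, this holds because $\Log'\neq0$. Near $z\in\Lambda$, we can write $\Log=a\xi^{e(z)}$ for a local coordinate $\xi$, and the branches of $Z$ are the curves $\xi=\zeta\ell^{m/e(z)}$ with $\zeta^{e(z)}=1$. We can thus expand the function $X$ at each point $x\in Z$ in the coordinate $T=\ell-\ell(x)$:
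\[ E(x,T)=\sum_{i\geq0}X_i(x)T^i. \]
The $X_i$ are analytic functions on $Z$, with $X_0=X$, and $w=X_1=dX/d\ell$ satisfies $w^m=V$. If $b\in C$ and $b^m\in M_f$, then $(X,\ell)\mapsto([b^m](X),b\ell)$ defines a map $\gamma_b:Z\to Z$ that fixes $o$ and commutes with $\mu_m$. We have
\begin{equation}\label{equiv}
[b^m]\bigl(E(x,T)\bigr)=E(\gamma_bx,bT).
\end{equation}

For a function $\sigma$ on some $Z_r$, let $\|\sigma\|$ be the upper limit of $|\sigma(x)|$ as $|X(x)|\to1$. If $\sigma$ is analytic on all of $Z$, then its maximum above $D[r]$ is attained above the circle $|X|=r$, as one sees from its characteristic polynomial over $D$. So in this case $\|\sigma\|=\sup_Z|\sigma|$. Note that $|w(x)|\to1$ as $|X(x)|\to1$.

\begin{lemm}\label{bounded}
The functions $X_j$ are bounded on $Z$.
\end{lemm}

\begin{proof}
This is clear for $j\leq1$. Let $j\geq2$. By induction and by \eqref{equiv} with $b=c$, the function $f'(X)X_j-c^jX_j\circ\gamma_c$ is bounded, by $B$ say. Let $B_r$ be the maximum of $|X_j|$ above $D[r]$. For $r$ close to $1$, we have $|f'|\geq|c|^{3/2}$ on the circle $|X|=r$, so that $|c|^{3/2}B_r\leq\max(B,|c|^2B_r)$. Hence $B_r\leq B|c|^{-3/2}$.
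\end{proof}

\begin{prop}\label{theta}
There is $\Theta\in Y+Y^2\cdot C\dcroc{Y}$ such that $E(x,\Theta(Y))\in\OO_C\dcroc{Y}$ for all $x\in Z$.
\end{prop}

\begin{proof}
Write $E(x,\Theta(Y))=\sum s_j(x)Y^j$, so that $s_0=X$ and $s_1=w$. Let $j\geq2$, and suppose that the coefficients of $\Theta$ of degree less than $j$ have been chosen so that $\|s_i\|\leq1$ for $i<j$. Adding $bY^j$ to $\Theta$ replaces $\sigma=s_j/w$ by $\sigma+b$. We have $\|\sigma\|=\|s_j\|$, which is finite by lemma \ref{bounded}. The nonempty sets $\{b\in C,\ \|\sigma+b\|\leq R\}$ are nested closed balls. Since $C$ is spherically complete, we can choose the coefficient of $Y^j$ in $\Theta$ so that $\|\sigma\|\leq\|\sigma+b\|$ for all $b\in C$. We claim that then $\|\sigma\|\leq1$.

Suppose that $\|\sigma\|=|d|>1$ with $d\in C$, and let $\tau=\sigma/d$. Choose $\eta>1$ such that $\kappa=\eta^m/|d|<1$, and then $r<1$ such that $|\tau|\leq\eta$ and $|w|^{-1}\leq\eta$ on $Z_r$. Let $\beta\in\Inv_f'(0)$ be so close to $1$ that $|\beta-1|\leq1/|d|$ and that $\Theta^{\circ-1}(\beta\Theta)$ is integral up to degree $j$. Let $u=[\beta^m]$. Putting $T=\Theta(Y)$ in \eqref{equiv} and comparing the coefficients of $Y$ and of $Y^j$, we get
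\[ u'(X(x))\,w(x)=\beta w(\gamma_\beta x),\qquad u'(X(x))\,s_j(x)\equiv\beta^js_j(\gamma_\beta x)\bmod\OO_C. \]
Hence $|\sigma(x)-\beta^{j-1}\sigma(\gamma_\beta x)|\leq\eta$ on $Z_r$, and so $|\tau(x)-\tau(\gamma_\beta x)|\leq\eta/|d|$ on $Z_r$.

Write $\prod_{\zeta\in\mu_m}(T-\tau\circ\zeta)=\sum_ia_i(X)T^i$. The $a_i$ are bounded analytic functions on the annulus $r<|X|<1$, and $|a_i\circ u-a_i|\leq\kappa$ there. As $\beta\to1$, the integral series $u$ tends to $X$ coefficientwise, hence uniformly on each $D[r_1]$. Since $\Inv_f'(0)$ is not discrete, we can apply lemma \ref{separate} with $g_1=X$ and $g_2=u$. It shows that $\|a_i-a_{i,0}\|\leq\kappa$, where $a_{i,0}$ is the constant term of $a_i$.

The monic polynomial $Q=\sum a_{i,0}T^i$ therefore satisfies $\|Q(\tau)\|\leq\kappa$. For $r'$ close to $1$, the function $\tau$ thus maps $Z_{r'}$ into a finite union of closed disks of radius less than $1$, centered at the roots of $Q$. By lemma \ref{connected}, it maps $Z_{r'}$ into one of these disks. So $\|\tau-b\|<1$ for some $b\in C$, which contradicts the choice of $\sigma$.
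\end{proof}

We can now finish the proof of Theorem B. Let $\Delta_x(Y)=E(x,\Theta(Y))-X(x)$, an integral series whose linear coefficient is $w(x)$. Let $\langle b\rangle=\Theta^{\circ-1}(b\Theta)$. If $b^m\in M_f$, then \eqref{equiv} reads
\[ (\delta_{X(x)}[b^m])\circ\Delta_x=\Delta_{\gamma_bx}\circ\langle b\rangle. \]
Let $|X(x)|$ tend to $1$, so that $|w(x)|$ and $|w(\gamma_bx)|$ tend to $1$. Solving for $\langle b\rangle$ and using \eqref{inverse}, we find that $\langle b\rangle\in\OO_C\dcroc{Y}$. Put $f_S=\langle c\rangle$. Solving instead for $\delta_{X(x)}f$, whose coefficient of $Y^q$ is a unit, we find that $1\leq\|f_S\|\cdot|w(x)|^{-2q}$. Hence $\|f_S\|=1$.

The series $\Theta$ is the logarithm of $f_S$, so it converges on $D$. The equation $w^m=V$ gives
\begin{equation}\label{ode}
\Delta_x'(Y)^m=V\bigl(X(x)+\Delta_x(Y)\bigr)\cdot\Theta'(Y)^m.
\end{equation}
Letting $|X(x)|$ tend to $1$ again, we get $(\Theta')^m\in1+Y\cdot\OO_C\dcroc{Y}$, so the roots of $\Theta$ are simple. The group $G_{f_S}$ contains $\Inv_f'(0)$, so it is not discrete. By Theorem A over $C$, the formal group $S$ with logarithm $\Theta$ is defined over $\OO_C$, and all the above series $\langle b\rangle$ are endomorphisms of $S$.

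Let $h=\Delta_o$ and $\Gamma=\{\langle\zeta\rangle,\ \zeta\in\mu_m\}$. We have $[b^m]\circ h=h\circ\langle b\rangle$ whenever $b^m\in M_f$. In particular, $h$ is $\Gamma$-invariant and $f\circ h=h\circ f_S$. It remains to see that $h\in X^m\cdot\OO_C\dcroc{X}^\times$. The function $\Log\circ h=a\Theta^m$ is unbounded, so $\|h\|=1$, and then $\|h'\|=1$ by \eqref{ode}. Suppose that $h(y)=0$ with $y\neq0$. Then $\Theta(y)=0$, so the series $h(S(y,Y))$ and $h(Y)$ both vanish at $0$ and have the same composite with $\Log$. They are therefore equal. For each $x\in D$, the series $h$ thus takes the same value at $x$ and at $S(y,x)$, and these two points are at distance $|y|$. Taylor's formula gives $|h'(x)|\leq|y|$ for all $x$, a contradiction. So $0$ is the only root of $h$. Since $\ord_0(h)=m$ and $\|h\|=1$, the proof is complete.

\section{Untilting the Carlitz module}\label{tilt}

We now prove Theorem C. We apply Lubin's quotient construction (page 344 of \cite{L94}) to a Lubin--Tate group of $\Qp(\mu_{p^n})$ and to its group of automorphisms $\mu_{p^n}$, and we let $n$ tend to infinity. The limit exists because these fields approach $\Fp(\!(t)\!)$, an idea that goes back to Krasner, Deligne and Fontaine--Wintenberger (see \cite{Del} and \cite{Win}).

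In this section $K$ is the completion of $\Qp(\mu_{p^\infty})$, and $v$ is normalized by $v(p)=1$. Let $\epsilon=(\zeta_n)_{n\geq0}$ be a compatible sequence of primitive $p^n$-th roots of unity. For $n\geq1$, let $\pi_n=\zeta_n-1$ and $\OO_n=\Zp[\zeta_n]$. Recall that the tilt $\OO^\flat$ of $\OO_{\Cp}$ is the set of sequences $x=(x^{(n)})_{n\geq0}$ in $\OO_{\Cp}$ with $(x^{(n+1)})^p=x^{(n)}$. It is the ring of integers of a complete algebraically closed field of characteristic $p$, for the valuation $v(x)=v(x^\sharp)$, where $x^\sharp=x^{(0)}$. Each map $x\mapsto x^{(n)}\bmod p$ is a continuous ring homomorphism. The element $t=\epsilon-1$ satisfies $t^{(n)}\equiv\pi_n\bmod p$ and $v(t)=p^nv(\pi_n)=p/(p-1)$.

Let $A=\Fp\dcroc{t}\subset\OO^\flat$. The Carlitz module is given by the additive series $\psi_t(T)=tT+T^p$ and $\psi_a=\sum a_i\psi_t^{\circ i}$ for $a=\sum a_it^i\in A$. Let $\Lambda^\flat\subset\OO^\flat$ be its module of $t$-power torsion points, and write $a*z=\psi_a(z)$. We say that $z$ has \emph{level} $k$ if its annihilator is $t^kA$. For $k\geq1$, there are $(p-1)p^{k-1}$ points of level $k$, each of valuation $v(t)/((p-1)p^{k-1})$. By an \emph{orbit}, we mean an orbit of $(1+t)^\ZZ$ in $\Lambda^\flat$. An orbit of level $k$ has $e_k=p^{\lceil\log_pk\rceil}$ elements, since this is the order of $1+t$ modulo $t^k$.

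Let $S_n$ be the Lubin--Tate formal $\OO_n$-module \cite{LT} with $[\pi_n](T)=\pi_nT+T^p$. In this section, brackets denote its endomorphisms. If $x\neq y$ are torsion points of $S_n$, then $v(x-y)$ is the valuation of a nonzero torsion point, so that
\begin{equation}\label{apart}
v(x-y)\leq v(\pi_n).
\end{equation}
For $a\in A$, let $a_n\in\OO_n$ be the value at $\pi_n$ of the lift of $a$ with coefficients in $\{0,\dots,p-1\}$.

\begin{lemm}\label{close}
Let $z\in\Lambda^\flat$. For $n$ large, there is a unique torsion point $z_n$ of $S_n$ with $v(z_n-z^{(n)})\geq1/2$. It is killed by $\pi_n^k$ if $z$ has level $k$. Given $z'\neq z$ and $a\in A$, we have $z_n'\neq z_n$ and $[a_n](z_n)=(a*z)_n$ for $n$ large.
\end{lemm}

\begin{proof}
If $z$ has level $k$, the monic polynomial $[\pi_n^k]$ of degree $p^k$ vanishes modulo $p$ at $z^{(n)}$. By \eqref{apart}, its root $z_n$ closest to $z^{(n)}$ satisfies $v(z_n-z^{(n)})\geq1-p^kv(\pi_n)$. This gives existence, and uniqueness follows from \eqref{apart}. We have $z_n\neq z_n'$ for $n$ large because $v((z-z')^{(n)})\to0$.

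For the last assertion, we may assume that $z\neq0$. Let $B\in T\cdot\OO_n\dcroc{T}$ lift the image of $\psi_a$ under the map $A\to\OO_n/p$ that sends $t$ to $\pi_n$. Then $B(z^{(n)})\equiv(a*z)^{(n)}\bmod p$. Let $d(T)=[a_n]-B=\sum d_jT^j$. Modulo $p$, we have $d_1\equiv0$ and
\[ d(\pi_nT+T^p)\equiv\pi_nd(T)+d(T)^p. \]
For $j\geq2$, the coefficients of $T^j$ show that $(\pi_n-\pi_n^j)d_j$ lies in the ideal generated by $p$, by the $\pi_nd_i$ with $i<j$, and by $d_{j/p}$ if $p\mid j$. By induction, $v(d_j)\geq1-(1+\log_pj)v(\pi_n)$. Hence
\[ v\bigl(d(z^{(n)})\bigr)\geq1+v(\pi_n)\cdot\inf_{j\geq1}\Bigl(j\,\frac{v(z)}{v(t)}-1-\log_pj\Bigr), \]
and the right-hand side tends to $1$. For $n$ large, the torsion point $[a_n](z_n)$ therefore satisfies $v([a_n](z_n)-(a*z)^{(n)})\geq1/2$.
\end{proof}

Let $h_n(T)=\prod_{\zeta\in\mu_{p^n}}[\zeta](T)$, which is $T^{p^n}$ times a unit. The series $h_n(T)-h_n(Y)$ vanishes at each $T=[\zeta](Y)$, so it is divisible by the product of the $T-[\zeta](Y)$. Setting $Y=0$ shows that the quotient is a unit:
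\begin{equation}\label{fibers}
h_n(T)-h_n(Y)\in\prod_{\zeta\in\mu_{p^n}}\bigl(T-[\zeta](Y)\bigr)\cdot\OO_n\dcroc{T,Y}^\times.
\end{equation}
The fibers of $h_n$ are thus the $\mu_{p^n}$-orbits. By lemma \ref{factor}, for each $a\in A$ there is $\phi_{a,n}\in X\cdot\OO_n\dcroc{X}$ such that
\[ \phi_{a,n}\circ h_n=h_n\circ[a_n]. \]
Comparing leading terms gives $\phi_{a,n}'(0)=a_n^{p^n}$.

\begin{lemm}\label{points}
For $z\in\Lambda^\flat$, the sequence $h_n(z_n)$ converges to a point $w(z)\in\MM_{\Cp}$ with $v(w(z))=v(z)$. We have $w(z)=w(z')$ if and only if $z$ and $z'$ lie in the same orbit. The valuations of the nonzero elements of the set $w(\Lambda^\flat)$ have an infinite sum.
\end{lemm}

\begin{proof}
We have $w(0)=0$. Let $z$ have level $k\geq1$, let $O$ be its orbit, and let $N=\prod_{y\in O}y\in\OO^\flat$. Since $(1+t)_n=\zeta_n$, lemma \ref{close} shows that for $n$ large, the $\mu_{p^n}$-orbit of $z_n$ consists of the $e_k$ distinct points $y_n$ with $y\in O$. Hence
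\[ h_n(z_n)=\Bigl(\prod_{y\in O}y_n\Bigr)^{p^n/e_k},\qquad\text{where}\quad v\Bigl(\prod_{y\in O}y_n-N^{(n)}\Bigr)\geq1/2. \]
Each $p$-th power improves this congruence by at least $1/2$. So $h_n(z_n)$ converges to $w(z)=(N^{1/e_k})^\sharp$, which depends only on $O$ and has valuation $v(z)$.

If $z'\notin O$, then \eqref{fibers} and \eqref{apart} give $v(h_n(z'_n)-h_n(z_n))\leq p^nv(\pi_n)=v(t)$ for $n$ large, so that $w(z')\neq w(z)$. The valuations of the points $w(z)$ coming from level $k$ therefore add up to $v(t)/e_k$. Since $e_k<pk$, the sum over all $k$ diverges.
\end{proof}

By \eqref{jensen}, a bounded series is determined by its values on $w(\Lambda^\flat)$. This is what allows us to pass from points to series.

\begin{prop}\label{limit}
For each $a\in A$, the sequence $\phi_{a,n}$ converges in every $\Hol(r)$, $r<1$, to a series $\phi_a\in X\cdot\OO_K\dcroc{X}$. We have
\[ \phi_a(w(z))=w(a*z),\qquad\phi_a\circ\phi_b=\phi_{ab},\qquad\phi_a'(0)=a^\sharp. \]
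\end{prop}

\begin{proof}
For $n$ large, $\phi_{a,n}(h_n(z_n))=h_n((a*z)_n)$. Integral series are $1$-Lipschitz, so $\phi_{a,n}(w(z))$ tends to $w(a*z)$.

Let $r<1$ and $\varepsilon>0$. By lemma \ref{points}, there are distinct points $w_1,\dots,w_N\in w(\Lambda^\flat)$ such that $P=\prod(X-w_i)$ satisfies $\|P\|_r=\prod\max(r,|w_i|)<\varepsilon$. Write $\phi_{a,n}=R_n+PQ_n$, where $Q_n$ is integral and $R_n$ is a polynomial of degree less than $N$. The sequence $R_n$ converges, because it interpolates the values of $\phi_{a,n}$ at the $w_i$, and $\|PQ_n\|_r<\varepsilon$. Hence $(\phi_{a,n})_n$ is a Cauchy sequence in $\Hol(r)$.

The first formula is now clear. The second one holds on $w(\Lambda^\flat)$, hence everywhere. The third follows from $a_n\equiv a^{(n)}\bmod p$.
\end{proof}

Let $f=\phi_t$ and $u=\phi_a$ with $a=1+t^{p+1}$. These two series commute, and $f$ is noninvertible and stable. The series $u$ is invertible. If $a^\sharp$ were a root of unity, then $a^N$ would lie in $\epsilon^{\Zp}=(1+t)^{\Zp}$ for some $N\geq1$. But the $t$-adic order of $a^N-1$ is $p+1$ times a power of $p$, while that of $(1+t)^s-1$ is a power of $p$ if $s\neq0$. So $u$ is stable.

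The series $f$ vanishes at the $p-1$ distinct points $w(z)$ with $z$ of level $1$. Their valuations add up to $v(t)=v(f'(0))$. Hence $f$ is the product of $X\prod(X-w(z))$ and a unit, and $\wideg(f)=p$.

Let $z$ have level $k\geq1$, and take $n$ large. The series $\phi_{t^k,n}\circ h_n=h_n\circ[\pi_n^k]$ vanishes to order $p^n$ at $z_n$. By \eqref{fibers}, the local degree of $h_n$ at $z_n$ is $p^n/e_k$. So $\phi_{t^k,n}$ vanishes to order $e_k$ at $h_n(z_n)$. In the limit, $f^{\circ k}=\phi_{t^k}$ vanishes to order at least $e_k$ at $w(z)$. The orbits of level at most $k$ thus account for at least
\[ 1+\sum_{i=1}^k(p-1)p^{i-1}=p^k \]
roots of $f^{\circ k}$, counted with multiplicity. As $\wideg(f^{\circ k})=p^k$, there are no other roots, and $e(w(z))=e_k$.

The multiplicities $e_k$ are unbounded. By lemma \ref{power}, $f$ is not semi-conjugate to an endomorphism of a formal group over any complete extension of $K$. This proves Theorem C.

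\begin{rema}
The map $a\mapsto\phi_a$ embeds $(1+tA)/(1+t)^{\Zp}$, a product of countably many copies of $\Zp$, into the group of invertible series that commute with $f$. The map $w$ identifies $\Lambda^\flat/(1+t)^\ZZ$ with $\Lambda$, compatibly with the action of the multiplicative monoid of $A$.
\end{rema}

\begin{thebibliography}{Wei26}

\bibitem[Ber19]{B19}
L.~Berger, \emph{Nonarchimedean dynamical systems and formal groups}, Proc. Amer. Math. Soc. \textbf{147} (2019), 1413--1419.

\bibitem[Deb26]{Deb}
M.~Debaisieux, \emph{Lubin's conjecture for height-one $p$-adic dynamical systems}, preprint, arXiv:2607.03257.

\bibitem[Del84]{Del}
P.~Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, Paris, 1984, 119--157.

\bibitem[HL16]{HL}
L.-C. Hsia and H.-C. Li, \emph{Ramification filtrations of certain abelian Lie extensions of local fields}, J. Number Theory \textbf{168} (2016), 135--153.

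\bibitem[Li96]{Li96}
H.-C. Li, \emph{When is a $p$-adic power series an endomorphism of a formal group?}, Proc. Amer. Math. Soc. \textbf{124} (1996), 2325--2329.

\bibitem[Li97a]{Li97}
H.-C. Li, \emph{Isogenies between dynamics of formal groups}, J. Number Theory \textbf{62} (1997), 284--297.

\bibitem[Li97b]{LiTAMS}
H.-C. Li, \emph{$p$-adic power series which commute under composition}, Trans. Amer. Math. Soc. \textbf{349} (1997), 1437--1446.

\bibitem[Li02]{Li02}
H.-C. Li, \emph{$p$-typical dynamical systems and formal groups}, Compositio Math. \textbf{130} (2002), 75--88.

\bibitem[LT65]{LT}
J.~Lubin and J.~Tate, \emph{Formal complex multiplication in local fields}, Ann. of Math. (2) \textbf{81} (1965), 380--387.

\bibitem[Lub94]{L94}
J.~Lubin, \emph{Nonarchimedean dynamical systems}, Compositio Math. \textbf{94} (1994), 321--346.

\bibitem[Poy24]{Poy}
L.~Poyeton, \emph{A criterion for Lubin's conjecture}, Rend. Sem. Mat. Univ. Padova (2024), doi:10.4171/RSMUP/161.

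\bibitem[Rit23]{Ritt}
J.~F. Ritt, \emph{Permutable rational functions}, Trans. Amer. Math. Soc. \textbf{25} (1923), 399--448.

\bibitem[Sar05]{GS05}
G.~Sarkis, \emph{On lifting commutative dynamical systems}, J. Algebra \textbf{293} (2005), 130--154.

\bibitem[Spe18]{JS}
J.~Specter, \emph{The crystalline period of a height one $p$-adic dynamical system}, Trans. Amer. Math. Soc. \textbf{370} (2018), 3591--3608.

\bibitem[Wei26]{Wei}
X.~Wei, \emph{On Berger's conjecture}, preprint, arXiv:2612.51034.

\bibitem[Win83]{Win}
J.-P. Wintenberger, \emph{Le corps des normes de certaines extensions infinies de corps locaux; applications}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{16} (1983), 59--89.

\end{thebibliography}
\end{document}
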